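\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[linktocpage=true,colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Que}[Thm]{Question}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Setting}[Thm]{Setting}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbG}{\mathbb{G}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcM}{\mathcal{M}}
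\newcommand{\mcO}{\mathcal{O}}
\newcommand{\msp}{\mathsf{p}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title[Laurent polynomials and rational charts]{A local inequality for Laurent polynomials and finite sets on toric varieties with no rational chart}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Each point of a smooth projective toric variety has a neighborhood isomorphic to an affine space.
We show that a finite set of points need not have a neighborhood isomorphic even to an open subset of an affine space.
Over every field and in every dimension $n\ge 86$, we construct a smooth projective toric variety for which no birational map to $\mbP^n$ is regular at all torus-fixed points.
Over $\mbC$, a birational map to a Mori fiber space that is regular at these points must be a toric map to a toric Fano variety.
We also show that uniform rationality does not descend along Galois extensions, even for varieties rational over the ground field.
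The proofs rest on a sharp bound for the singularities of a Laurent polynomial in terms of the lattice diameter of its Newton polytope.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unless stated otherwise, the ground field $k$ is algebraically closed and of any characteristic.
We write $M$ and $N$ for dual lattices of rank $n$, and $T=\Spec k[M]$ for the associated torus.

\subsection{A local inequality for Laurent polynomials}

The method of maximal singularities \cite{IM71,Cor00} rules out a birational map by showing that the linear system defining it would be more singular than its degree allows.
It needs a bound for singularities in terms of global data.
On a commutative algebraic group such bounds can be very strong: by a theorem of Koll\'ar \cite[Theorem 17.13]{Kol95}, a complex principally polarized abelian variety and its theta divisor form a log canonical pair.

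We begin with a bound of this kind on a torus.
The \emph{lattice diameter} of a polytope $P\subset M_{\mbR}$ is
\[
c(P)=\sup\{\,s\ge 0 \mid sm\in P-P \text{ for some nonzero } m\in M\,\}.
\]
For a prime divisor $E$ on a normal variety birational to $T$, let $\xi_E\in N$ record the orders of the characters along $E$, and let $A(E)-1$ be the order along $E$ of the invariant volume form.

\begin{Thm}[{$=$ Theorem~\ref{thm:ineq}}]\label{main:ineq}
For a nonzero Laurent polynomial $f$ with Newton polytope $P$, and for every $E$, we have
\[
\ord_E f\le \min_{m\in P}\pair{m}{\xi_E}+c(P)\,A(E).
\]
In particular, the log canonical threshold of $f$ on $T$ is at least $1/c(P)$.
\end{Thm}

No nondegeneracy condition is imposed on $f$, and the constant does not involve the dimension.
The proof uses the Cartier operator in the way familiar from the theory of $F$-pure pairs \cite{HW02,BK05}.
A related link between successive minima of polytopes and local positivity on toric varieties is due to Ambro and Ito \cite{AI20}.

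\subsection{Applications to rational charts}

A \emph{chart} of an $n$-dimensional variety is a Zariski open subset isomorphic to an open subset of $\mbA^n$.
A variety covered by charts is called \emph{uniformly rational}.
The notion goes back to Gromov \cite{Gro89}, who asked whether all smooth rational varieties have this property.
It is preserved by blow-ups with smooth centers \cite{Gro89,BHSV08,BB14}, and it holds for smooth rational varieties with a torus action of complexity one \cite{LP19}.
Banecki \cite{Ban24} proved the analogous uniformity statement for retract rationality.

\subsubsection{Finite sets on toric varieties}

Smooth toric varieties are the basic examples of uniformly rational varieties.
We consider the semi-local form of Gromov's question for them.

\begin{Que}\label{que}
Is every finite subset of a smooth projective toric variety contained in a chart?
\end{Que}

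Projectivity is needed, since on a smooth complete non-projective variety some finite set has no affine neighborhood \cite{Kle66}.
For flag varieties the corresponding question has a positive answer, by taking a general translate of the big cell.
For toric varieties the answer becomes positive after multiplying by a torus (Remark~\ref{rem:stable}), so an obstruction cannot come from a stable invariant.
We do not know of an earlier answer to Question~\ref{que}.
We show that it is negative in a strong sense.

\begin{Thm}[{$=$ Theorem~\ref{thm:chart}}]\label{main:chart}
Suppose that $n\ge 86$ or $n\in\{32,48\}$.
There is a smooth projective fan of dimension $n$ whose toric variety $X$, over an arbitrary field, has the following property.
No birational map $X\dashrightarrow\mbP^n$ is regular at all torus-fixed points of $X$.
In particular, no chart contains all these points.
\end{Thm}

We do not determine the least dimension in which such an example exists.

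The geometric input is a construction of smooth projective toric varieties all of whose nontrivial nef divisors have almost round polytopes (Theorem~\ref{thm:round}).
The closest earlier result is that of Fujino and Sato \cite{FS09}, who found smooth projective toric varieties on which every nontrivial nef divisor is big.

\subsubsection{Mori fiber structures}

Although $X$ is rational, it behaves like a birationally rigid variety once the fixed points are required to stay outside the base locus.

\begin{Thm}[{$=$ Theorem~\ref{thm:Mori}}]
Let $k=\mbC$ and let $X$ be the variety constructed for Theorem~\ref{main:chart}.
Let $Y\to S$ be a Mori fiber space, and let $\varphi\colon X\dashrightarrow Y$ be a birational map that is regular at all torus-fixed points.
Then $S$ is a point, $Y$ is a toric Fano variety, and $\varphi$ is $T$-equivariant.
\end{Thm}

Conclusions of a similar shape are obtained in \cite{CDK23} for maps that are equivariant under a large finite group normalizing the torus.
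No equivariance is assumed here.

\subsubsection{Galois descent}

Over a non-closed field, a closed point gives a finite set of geometric points.
This leads to the following.

\begin{Thm}[{see Theorem~\ref{thm:descent}}]
There is a smooth projective $\mbQ$-rational variety $W$ such that $W_{\overline{\mbQ}}$ is toric, and hence covered by affine spaces, while some closed point of $W$ lies in no chart defined over $\mbQ$.
\end{Thm}

\section{Preliminaries}

We follow \cite{CLS11} for toric varieties and \cite{KM98} for birational geometry.

\subsection{Divisors over a torus}

The character attached to $m\in M$ is denoted by $\chi^m$.
Fix coordinates $t_1,\dots,t_n$ on $T$ given by a basis of $M$, and put
\[
\omega=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n}.
\]

\begin{Def}
A \emph{prime divisor of $k(T)$} is a prime divisor $E$ on a normal variety with function field $k(T)$.
We identify two such divisors if they define the same valuation.
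We define $A(E)\in\mbZ$ and $\xi_E\in N$ by
\[
A(E)=\ord_E\omega+1,\qquad \pair{m}{\xi_E}=\ord_E\chi^m\quad(m\in M).
\]
\end{Def}

Thus $A(E)$ is the log discrepancy of $E$ with respect to a smooth complete toric variety and its boundary.
This pair has simple normal crossings, so $A(E)\ge 0$.

\begin{Lem}\label{lem:interior}
Suppose that $\xi_E=0$.
Then either $E$ is a prime divisor on $T$ and $A(E)=1$, or $A(E)\ge 2$.
\end{Lem}

\begin{proof}
The valuation ring of $E$ contains $k[M]$, so the birational map to $T$ is a morphism at the generic point of $E$.
If $E$ is contracted, the Jacobian of this morphism vanishes along $E$.
Since $\omega$ generates the canonical sheaf of $T$, the assertion follows.
\end{proof}

\subsection{Linear systems and Newton polytopes}

The support function of a compact convex set $Q\subset M_{\mbR}$ is
\[
h_Q(\xi)=\max_{m\in Q}\pair{m}{\xi}\qquad(\xi\in N_{\mbR}).
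\]
Let $X$ be the toric variety of a smooth projective fan $\Sigma$.
For a maximal cone $\sigma\in\Sigma$, we denote the corresponding torus-fixed point by $\msp_\sigma$.

A linear system is \emph{mobile} if it has positive dimension and no fixed component.
Let $\mcM$ be a mobile linear system on $X$.
It is contained in $|D|$ for a $T$-invariant divisor $D$, so it corresponds to a finite-dimensional space $V\subset k[M]$ of Laurent polynomials without a common factor.
The \emph{Newton polytope} $Q$ of $\mcM$ is the convex hull of all exponents occurring in $V$.
It is the Newton polytope of a general element of $V$, and it is well defined up to translation.
It contains two distinct lattice points, so
\begin{equation}\label{eq:cone}
c(Q)\ge 1.
\end{equation}

\begin{Lem}\label{lem:linear}
If $\msp_\sigma$ is not a base point of $\mcM$, then $h_Q$ is linear on $-\sigma$.
\end{Lem}

\begin{proof}
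On $\Spec k[\sigma^\vee\cap M]$ the sheaf $\mcO_X(D)$ is generated by a character $\chi^{m_\sigma}$.
Hence $Q\subset m_\sigma+\sigma^\vee$.
A section is nonzero at $\msp_\sigma$ exactly when its coefficient at $\chi^{m_\sigma}$ is nonzero, so $m_\sigma\in Q$.
Therefore $h_Q(-\xi)=-\pair{m_\sigma}{\xi}$ for $\xi\in\sigma$.
\end{proof}

Put $\ord_EV=\min\{\ord_Ef\mid 0\neq f\in V\}$.
For $t>0$ and $u\in M_{\mbR}$ we define
\begin{equation}\label{eq:e}
e_{t,u}(E)=A(E)-1-t\bigl(\ord_EV-\pair{u}{\xi_E}\bigr).
\end{equation}

\begin{Lem}\label{lem:adjoint}
Let $Y$ be a normal projective variety birational to $X$, and let $\mcM_Y$ be the birational transform of $\mcM$.
Then
\[
K_Y+t\mcM_Y\sim_{\mbR}\sum_{E\subset Y}e_{t,u}(E)\,E.
\]
\end{Lem}

\begin{proof}
The divisor of $\omega$ on $Y$ is $\sum(A(E)-1)E$.
The members of $\mcM_Y$ are the divisors $\dv(f)-\sum(\ord_EV)E$ with $0\ne f\in V$.
Finally, $\sum\pair{u}{\xi_E}E$ is a real linear combination of divisors of characters.
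\end{proof}

\subsection{Euclidean lattices}

Give $N_{\mbR}$ a Euclidean norm and $M_{\mbR}$ the dual norm.
We write $B$ for the closed unit ball in either space, and $\lambda(N)$, $\lambda(M)$ for the lengths of the shortest nonzero lattice vectors.

\begin{Lem}\label{lem:lattice}
If $n\ge 86$ or $n\in\{32,48\}$, then the norm can be chosen so that $\lambda(M)\lambda(N)>4$.
\end{Lem}

\begin{proof}
Let $v_n$ be the volume of the unit ball in $\mbR^n$.
By the Conway--Thompson theorem \cite[Chapter II, Theorem 9.5]{MH73}, there is a self-dual Euclidean lattice of rank $n$ whose minimal squared length is at least the integer closest to $(\frac53v_n^{-1})^{2/n}$.
Since $\Gamma(x+1)\ge(x/e)^x$, we have $v_n^{-2/n}\ge n/(2\pi e)$, which exceeds $5$ for $n\ge86$.
This gives $\lambda(M)\lambda(N)\ge5$.

In rank $48$ there is a self-dual lattice of minimal squared length $6$ \cite{CS99}.
In rank $32$ there is a lattice $N$ of minimal squared length $6$ whose dual is isometric to $\frac1{\sqrt2}N$ \cite{Que95}.
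The products are $6$ and $\sqrt{18}$, respectively.
\end{proof}

\section{Local inequalities for Laurent polynomials}

\subsection{The Cartier operator}

Suppose that $k$ has characteristic $p>0$.
The Cartier operator $\mcC$ is an additive self-map of the space of rational $n$-forms, depending only on the function field.
We use the following standard properties (see \cite[Section 1.3]{BK05}).
\begin{itemize}
\item $\mcC(g^p\eta)=g\,\mcC(\eta)$ for every rational function $g$.
\item If $\eta$ is regular on a smooth variety, then so is $\mcC(\eta)$.
\item $\mcC(\chi^m\omega)$ equals $\chi^{m/p}\omega$ if $m\in pM$, and vanishes otherwise.
\end{itemize}

\begin{Lem}\label{lem:Cartier}
Let $E$ be a prime divisor of $k(T)$, let $\eta$ be a nonzero rational $n$-form, and let $q=p^j$.
Then
\[
q\bigl(\ord_E\mcC^j(\eta)+1\bigr)\ge\ord_E\eta+1.
\]
\end{Lem}

\begin{proof}
By induction it suffices to treat $j=1$.
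Write $\ord_E\eta=pb+i$ with $0\le i\le p-1$, and let $z$ be a uniformizer at $E$.
A normal variety over $k$ is smooth at the generic point of $E$, and $z^{-pb}\eta$ is regular there.
Hence $\ord_E\mcC(\eta)\ge b$, and $p(b+1)\ge pb+i+1$.
\end{proof}

\subsection{The inequality}

\begin{Thm}\label{thm:ineq}
Let $f\in k[M]$ be nonzero with Newton polytope $P$, and let $E$ be a prime divisor of $k(T)$.
Then
\[
\ord_Ef\le\min_{m\in P}\pair{m}{\xi_E}+c(P)\,A(E).
\]
\end{Thm}

\begin{proof}
Choose a vertex $w$ of $P$ at which the minimum is attained, and put $g=\chi^{-w}f$.
We must show that $\ord_Eg\le c(P)A(E)$.

Assume first that $k$ has characteristic $p>0$.
Fix $c>c(P)$, let $q=p^j$ be large, and put $a=\lfloor q/c\rfloor$.
The exponents of $g^a$ lie in $a(P-P)$.
If one of them were $qm$ with $0\ne m\in M$, we would have $c(P)\ge q/a\ge c$, which is false.
The constant term of $g^a$ is nonzero, because $0$ is a vertex of the Newton polytope of $g$.
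It follows that $\mcC^j(g^a\omega)$ is a nonzero constant multiple of $\omega$.
Lemma~\ref{lem:Cartier} now gives
\[
qA(E)\ge a\ord_Eg+A(E).
\]
We divide by $a$, let $j\to\infty$, and then let $c\to c(P)$.

Assume next that $k$ has characteristic $0$.
Choose a smooth affine variety $U$ birational to $T$ on which $E$ is a smooth prime divisor with an equation $z$.
After shrinking $U$ around the generic point of $E$, the map $U\setminus E\to T$ is an open embedding and
\[
t_i=z^{b_i}u_i,\qquad g=z^bu_0,\qquad\omega=z^{A(E)-1}\omega_0,
\]
where $u_0,\dots,u_n$ are units on $U$ and $\omega_0$ generates the canonical sheaf of $U$.
All these data are defined over a finitely generated subring $R\subset k$.
After inverting an element of $R$, the listed properties hold over $R$, the nonzero coefficients of $f$ are units, and both $U$ and $E$ are smooth over $R$ with geometrically irreducible fibers.
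The geometric fiber over a closed point of $\Spec R$ is then an instance of the theorem in positive characteristic with the same $P$, $\xi_E$, $A(E)$ and $\ord_Eg$.
\end{proof}

\begin{Ex}
Let $f=(1-t_1)^d$ and let $E$ be the divisor $t_1=1$.
Then $c(P)=d$, $\xi_E=0$ and $A(E)=1$, so equality holds.
\end{Ex}

\subsection{Exclusion of non-toric divisors}

Condition \eqref{eq:Fine} below says that $tu$ lies in the Fine interior of $tQ$ (see the appendix to Section 4 of \cite{Rei87}).

\begin{Prop}\label{prop:NF}
Let $\mcM$ be a mobile linear system on a smooth projective toric variety, with Newton polytope $Q$.
Suppose that $t>0$ and $u\in M_{\mbR}$ satisfy $t\,c(Q)<\frac12$ and
\begin{equation}\label{eq:Fine}
t\bigl(h_Q(\xi)-\pair{u}{\xi}\bigr)\ge1\quad\text{for every nonzero }\xi\in N.
\end{equation}
Then the following assertions hold.
\begin{enumerate}
\item $e_{t,u}(E)\ge0$ for every prime divisor $E$ of $k(T)$.
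\item $e_{t,u}(E)=0$ for every prime divisor $E$ on $T$. Any other $E$ with $e_{t,u}(E)=0$ has $A(E)=0$.
\item On every normal projective variety $Y$ birational to $T$, the divisors $K_Y+t\mcM_Y$ and $K_Y+\frac12\mcM_Y$ are $\mbR$-linearly equivalent to effective divisors.
\end{enumerate}
\end{Prop}

\begin{proof}
Write $\xi=\xi_E$.
Theorem~\ref{thm:ineq}, applied to a general element of $V$, gives $\ord_EV\le-h_Q(-\xi)+c(Q)A(E)$.
Substituting into \eqref{eq:e}, we obtain
\begin{equation}\label{eq:key}
e_{t,u}(E)\ge\bigl(1-t\,c(Q)\bigr)A(E)-1+t\bigl(h_Q(-\xi)-\pair{u}{-\xi}\bigr).
\end{equation}

If $\xi\ne0$, then \eqref{eq:Fine} and \eqref{eq:key} give $e_{t,u}(E)\ge\frac12A(E)\ge0$.

Suppose that $\xi=0$.
If $E$ is a divisor on $T$, then $A(E)=1$, and $\ord_EV=0$ because $\mcM$ is mobile.
Hence $e_{t,u}(E)=0$.
Otherwise $A(E)\ge2$ by Lemma~\ref{lem:interior}, and \eqref{eq:key} gives $e_{t,u}(E)>\frac12A(E)-1\ge0$.

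This proves (1) and (2).
We have $t<\frac12$ by \eqref{eq:cone}, so (3) follows from (1) and Lemma~\ref{lem:adjoint}.
\end{proof}

\section{Toric varieties with round nef polytopes}

In this section $n\ge4$ and $N_{\mbR}$ carries an arbitrary Euclidean norm.
A fan or a polytope is \emph{symmetric} if it is preserved by multiplication by $-1$.
We prove the following.

\begin{Thm}\label{thm:round}
For every $\kappa>1$ there is a symmetric smooth projective fan $\Sigma$ in $N_{\mbR}$ with the following property.
If $Q\subset M_{\mbR}$ is a polytope, not a point, and $h_Q$ is linear on every cone of $\Sigma$, then
\[
u+rB\subset Q\subset u+\kappa rB
\]
for some $u\in M_{\mbR}$ and $r>0$.
\end{Thm}

Fix $0<\varepsilon<1$ with $\kappa(1-\varepsilon)>1$.
Fix also a symmetric simple polytope $\Pi\subset N_{\mbR}$ such that
\[
B\subset\Pi\subset\sqrt{1+\varepsilon^2}\,B.
\]
To get one, intersect sufficiently many symmetric slabs containing $B$ and perturb their widths generically.
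By a \emph{chord} we mean a segment joining two distinct vertices of a $2$-dimensional face of $\Pi$.

We first show that a support function which is affine on all chords belongs to an almost round body.
Chords cross one another, so their cones cannot belong to one fan.
We then show that arbitrarily small perturbations of them do fit into a smooth projective fan.

\subsection{Support functions affine on the chords}

The next lemma is a variant of the classical fact that simplicial polytopes are indecomposable under Minkowski sums \cite{She63}.

\begin{Lem}\label{lem:chords}
Let $Q\subset M_{\mbR}$ be a compact convex set with more than one point.
If $h_Q$ is affine on every chord, then $u+(1-\varepsilon)rB\subset Q\subset u+rB$ for some $u\in M_{\mbR}$ and $r>0$.
\end{Lem}

\begin{proof}
Write $h=h_Q$.
Let $F$ be a $2$-dimensional face of $\Pi$, and let $g_F$ be the affine function on $F$ that agrees with $h$ at three chosen vertices.
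Any fourth vertex forms a convex quadrilateral with these three, and $h-g_F$ is affine on both of its diagonals.
It vanishes at both ends of one diagonal, hence at the crossing point, hence along the other diagonal.
So $g_F$ agrees with $h$ at all vertices of $F$.

Since $\Pi$ is simple, a vertex $v$ and its $n$ neighbors are affinely independent.
Let $g_v$ be the affine function on $N_{\mbR}$ that agrees with $h$ at these points.
Let $w$ be a neighbor of $v$, and let $w'\ne v$ be a neighbor of $w$.
As $\Pi$ is simple, the edges $wv$ and $ww'$ lie in a $2$-dimensional face $F$.
The functions $g_v$ and $g_F$ agree at $v$ and at its two neighbors in $F$, so they agree on $F$.
In particular $g_v(w')=h(w')$.
Thus $g_v$ agrees with $h$ at $w$ and at all its neighbors, which means that $g_v=g_w$.
The edge graph of $\Pi$ is connected, so there are $u\in M_{\mbR}$ and $r\in\mbR$ with
\[
h(v)=\pair{u}{v}+r\quad\text{for every vertex $v$ of $\Pi$}.
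\]

Translating $Q$, we may assume that $u=0$.
By convexity $h\le r$ on $\Pi$, and hence on $B$.
So $Q\subset rB$, and $r>0$.
For a unit vector $\xi$, some vertex $v$ has scalar product at least $1$ with $\xi$, because $\xi\in\Pi$.
Then $|v-\xi|^2\le(1+\varepsilon^2)-2+1=\varepsilon^2$, and
\[
h(\xi)\ge h(v)-h(v-\xi)\ge(1-\varepsilon)r.
\]
Therefore $(1-\varepsilon)rB\subset Q$.
\end{proof}

\subsection{Approximating the chords by smooth cones}

\begin{Lem}\label{lem:dense}
For any nonempty open cones $C,C'\subset N_{\mbR}$ there are $\rho\in C$ and $\rho'\in C'$ that form part of a basis of $N$.
\end{Lem}

\begin{proof}
Choose a primitive vector $\rho\in C\cap N$, and let $\pi$ be the projection to $N_{\mbR}/\mbR\rho$.
Take an open ball $D\subset C'$, and let $D'$ be the concentric ball of half the radius.
The cone over $\pi(D')$ contains infinitely many primitive vectors of $N/\mbZ\rho$, since this lattice has rank at least $2$.
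So there are primitive vectors $\pi(sd)$ with $d\in D'$ and $s$ arbitrarily large.
Each has a lift $\rho'\in N$ within distance $|\rho|$ of $sd$.
For large $s$ we have $\rho'\in sD\subset C'$.
\end{proof}

\begin{Lem}\label{lem:fan}
For every $\delta>0$ there is a symmetric smooth projective fan $\Sigma_\delta$ with the following property.
For each chord $[v,w]$, some cone of $\Sigma_\delta$ contains points $v',w'$ with $|v-v'|<\delta$ and $|w-w'|<\delta$.
\end{Lem}

\begin{proof}
We make all choices for one face $F$ in each pair $\{F,-F\}$ of $2$-dimensional faces, and use their negatives for $-F$.

\smallskip
\noindent\textit{Step 1: separating the chords.}
Shrink the chords of $F$ slightly towards the barycenter of $F$.
We obtain closed segments $I_{F,1},I_{F,2},\dots$ in the relative interior of $F$.
Choose $b_F\in M_{\mbR}$ with $b_F=1$ on $F$ and $b_F<1$ on $\Pi\setminus F$.
Then $b_{F'}<1$ on $I_{F,i}$ for every $2$-dimensional face $F'\ne F$.

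The linear span of $F$ meets $\ker b_F$ in dimension $2$.
Since $n\ge4$, there is $a_F\in\ker b_F$ outside this span.
Choose $c_F\in M_{\mbR}$ that vanishes on $F$ and has $\pair{c_F}{a_F}=1$.
For small $\eta>0$ put
\[
J_{F,i}=I_{F,i}+i\eta\,a_F,\qquad
\ell_{F,j}=(1-j^2\eta^2)\,b_F+2j\eta\,c_F.
\]
On $J_{F,i}$ the function $\ell_{F,j}$ is constant, with value
\[
1+\eta^2\bigl(i^2-(i-j)^2\bigr).
\]
As a function of $j$, this has a unique maximum at $j=i$, where it exceeds $1$.
For $F'\ne F$ we have $\ell_{F',j}<1$ on $J_{F,i}$ once $\eta$ is small.

We now index the segments by a single letter $J$, and write $\ell_J$ for the corresponding functional.
We have shown that
\begin{equation}\label{eq:strict}
\ell_J>1\quad\text{and}\quad\ell_J>\ell_{J'}\qquad\text{on }J,\text{ for all }J'\ne J.
\end{equation}
We may assume that the endpoints of each $J$ are within $\delta/2$ of those of the chord it came from.

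\smallskip
\noindent\textit{Step 2: a projective fan.}
The inequalities \eqref{eq:strict} are strict, so we can perturb the $\ell_J$ symmetrically to lie in $M_{\mbQ}$.
Let $P$ be the convex hull of the $\ell_J$ and of $\pm m_1,\dots,\pm m_n$, where $m_1,\dots,m_n$ is a basis of $M_{\mbQ}$ consisting of very short vectors.
The domains of linearity of $h_P$ form a symmetric projective fan.
By \eqref{eq:strict}, each $J$ lies in the interior of the maximal cone $\sigma_J$ on which $h_P=\ell_J$, and these cones are distinct.

By Lemma~\ref{lem:dense} there are $\rho_J,\rho'_J\in N$ in the interior of $\sigma_J$ that form part of a basis and whose rays pass within $\delta/2$ of the two endpoints of $J$.
Perform the star subdivision at $\rho_J$.
All maximal cones inside $\sigma_J$ now have $\rho_J$ as a ray.
Hence, after a further star subdivision at $\rho'_J$, the smooth cone $\Cone(\rho_J,\rho'_J)$ belongs to the fan.
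These operations affect only the interior of $\sigma_J$, so we can carry them out for all $J$.
The result is symmetric, and it is projective by \cite[Proposition 11.1.6]{CLS11}.

\smallskip
\noindent\textit{Step 3: resolution.}
Toric resolution of singularities consists of star subdivisions that leave every smooth cone intact \cite[Proposition 11.1.7 and Theorem 11.1.9]{CLS11}.
No cone contains both a nonzero vector and its negative, so the star subdivisions at $\rho$ and $-\rho$ commute and involve different cones.
We can therefore run the resolution by subdividing at opposite vectors simultaneously.
This yields a symmetric smooth projective fan containing all the cones $\Cone(\rho_J,\rho'_J)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:round}}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Suppose that none of the fans $\Sigma_{1/j}$ of Lemma~\ref{lem:fan} has the required property, and let $Q_j$ be a polytope violating it for $\Sigma_{1/j}$.
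After translation and scaling, $Q_j$ contains $0$ and has diameter $1$.
By the Blaschke selection theorem, a subsequence converges to a compact convex set $Q$ of diameter $1$.
The support functions then converge uniformly on bounded sets.

Every chord is a limit of segments on which $h_{Q_j}$ is affine.
Hence $h_Q$ is affine on every chord, and Lemma~\ref{lem:chords} gives $u$ and $r>0$ with
\[
(1-\varepsilon)r\le h_Q(\xi)-\pair{u}{\xi}\le r\qquad\text{for }|\xi|=1.
\]
Since $\kappa(1-\varepsilon)>1$, we can choose $r'$ with $r/\kappa<r'<(1-\varepsilon)r$.
By uniform convergence, $u+r'B\subset Q_j\subset u+\kappa r'B$ for large $j$ in the subsequence.
This contradicts the choice of $Q_j$.
\end{proof}

\section{Birational maps regular at the fixed points}

\begin{Setting}\label{setting}
Let $n\ge86$ or $n\in\{32,48\}$.
By Lemma~\ref{lem:lattice}, we can fix a Euclidean norm and a number $\kappa>1$ with
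\[
4\kappa<\lambda(M)\lambda(N).
\]
Let $\Sigma$ be a fan given by Theorem~\ref{thm:round} for these choices, and let $X$ be its toric variety.
\end{Setting}

\begin{Thm}\label{thm:chart}
Let $X$ be as in Setting~\ref{setting}, over an arbitrary field.
Then no birational map $X\dashrightarrow\mbP^n$ is regular at all torus-fixed points.
\end{Thm}

\begin{Thm}\label{thm:Mori}
Let $X$ be as in Setting~\ref{setting}, with $k=\mbC$.
Let $Y\to S$ be a Mori fiber space, and let $\varphi\colon X\dashrightarrow Y$ be a birational map regular at all torus-fixed points.
Then $S$ is a point, $Y$ is a toric Fano variety, and $\varphi$ is $T$-equivariant.
\end{Thm}

As usual, the total space of a Mori fiber space is projective, $\mbQ$-factorial and terminal.

\subsection{Adjoint divisors and proof of Theorem~\ref{thm:chart}}

\begin{Prop}\label{prop:adjoint}
Let $X$ be as in Setting~\ref{setting}, and let $\mcM$ be a mobile linear system on $X$ whose base locus contains no torus-fixed point.
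Then the hypotheses of Proposition~\ref{prop:NF} hold for some $t$ and $u$.
In particular, $K_Y+\frac12\mcM_Y$ is $\mbR$-linearly equivalent to an effective divisor on every normal projective variety $Y$ birational to $X$.
\end{Prop}

\begin{proof}
Let $Q$ be the Newton polytope of $\mcM$.
By Lemma~\ref{lem:linear} and the symmetry of $\Sigma$, the function $h_Q$ is linear on every cone of $\Sigma$.
Theorem~\ref{thm:round} gives $u+rB\subset Q\subset u+\kappa rB$.
Consequently
\[
c(Q)\le\frac{2\kappa r}{\lambda(M)},\qquad
h_Q(\xi)-\pair{u}{\xi}\ge r\lambda(N)\quad(0\ne\xi\in N).
\]
Put $t=1/(r\lambda(N))$.
Then \eqref{eq:Fine} holds, and $t\,c(Q)\le2\kappa/(\lambda(M)\lambda(N))<\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chart}]
We may extend the ground field to its algebraic closure.
Suppose that such a map exists, and let $\mcM$ be the birational transform of the system of hyperplanes.
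Its base locus is the indeterminacy locus of the map, so Proposition~\ref{prop:adjoint} applies with $Y=\mbP^n$.
But $K_Y+\frac12\mcM_Y$ has degree $-(n+1)+\frac12<0$.
\end{proof}

\begin{Rem}\label{rem:stable}
Let $Z$ be a finite subset of any smooth projective toric variety $X'$ of dimension $n$ and Picard rank $\rho$.
The Cox construction \cite[Chapter 5]{CLS11} gives a $\mbG_m^\rho$-torsor over $X'$ whose total space is open in $\mbA^{n+\rho}$.
Since $X'$ is projective, every line bundle is trivial near $Z$, and so the torsor is trivial over a neighborhood $U$ of $Z$.
Thus $U\times\mbG_m^\rho$ is isomorphic to an open subset of $\mbA^{n+\rho}$.
For the fixed points of the variety in Setting~\ref{setting}, Theorem~\ref{thm:chart} shows that $U$ itself admits no birational morphism to $\mbA^n$.
\end{Rem}

\subsection{Mori fiber spaces and proof of Theorem~\ref{thm:Mori}}

\begin{proof}[Proof of Theorem~\ref{thm:Mori}]
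Suppose that $\dim S>0$.
Let $\mcM_Y$ be the pullback of a very ample linear system on $S$, and let $\mcM$ be its transform on $X$.
No torus-fixed point is a base point of $\mcM$.
By Proposition~\ref{prop:adjoint}, $K_Y+\frac12\mcM_Y$ is equivalent to an effective divisor.
This is impossible, since it is negative on the curves in the fibers and these curves cover $Y$.
Hence $S$ is a point.

Now choose $\mu>0$ such that $-\mu K_Y$ is very ample.
Let $\mcM$ be the transform of $\mcM_Y=|{-\mu K_Y}|$, let $Q$ be its Newton polytope, and put $t=1/\mu$.
We claim that the hypotheses of Proposition~\ref{prop:NF} hold for this $t$.

By Proposition~\ref{prop:adjoint}, there is $t_1$ with $t_1c(Q)<\frac12$ such that $K_Y+t_1\mcM_Y$ is equivalent to an effective divisor.
Then $t\le t_1$, so $t\,c(Q)<\frac12$.
For any resolution $\pi\colon Z\to Y$ we have
\begin{equation}\label{eq:discrepancy}
K_Z+t\mcM_Z\sim_{\mbQ}K_Z-\pi^*K_Y=\sum_Ea_E(Y)\,E.
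\end{equation}
Here $a_E(Y)$ is the discrepancy, which is positive exactly when $E$ is $\pi$-exceptional.
Taking $Z$ to dominate $X$ and pushing forward, we see that $K_X+t\mcM$ is $\mbQ$-linearly equivalent to an effective divisor, and hence to a $T$-invariant one.
In terms of the boundary divisors $D_\rho$, indexed by the primitive ray generators $\rho$ of $\Sigma$,
\[
K_X+t\mcM\sim_{\mbQ}\sum_\rho\bigl(t\,h_Q(-\rho)-1\bigr)D_\rho.
\]
So there is $u\in M_{\mbQ}$ for which the inequality in \eqref{eq:Fine} holds at every $\xi=-\rho$, that is, at every primitive ray generator.
As $\Sigma$ is smooth and $h_Q$ is linear on its cones, it holds at every nonzero $\xi\in N$.
This proves the claim.

By Lemma~\ref{lem:adjoint} and Proposition~\ref{prop:NF}, the divisor $\sum_{E\subset Z}e_{t,u}(E)E$ is effective and $\mbR$-linearly equivalent to \eqref{eq:discrepancy}.
Its image on $Y$ is effective and numerically trivial, hence zero.
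Both divisors are therefore $\pi$-exceptional, and they coincide by the negativity lemma \cite[Lemma 3.39]{KM98}.
Since $Z$ is arbitrary, $e_{t,u}(E)=a_E(Y)$ for every prime divisor $E$ of $k(T)$.
In particular, $E$ is a divisor on $Y$ if and only if $e_{t,u}(E)=0$.

By Proposition~\ref{prop:NF}~(2), the prime divisors on $Y$ are all the prime divisors on $T$, together with finitely many divisors $E_1,\dots,E_l$ with $A(E_i)=0$.
Each $E_i$ has log discrepancy zero for the boundary of $X$.
It is therefore obtained by repeatedly blowing up boundary strata \cite[Lemmas 2.29 and 2.45]{KM98}, and so it is a toric valuation.
The divisor of $\omega$ on $Y$ is $-\sum E_i$, whence
\[
H^0(Y,-\mu K_Y)=\{\,f\in k[M]\mid\ord_{E_i}f\ge-\mu\text{ for all }i\,\}.
\]
This space is spanned by characters and it embeds $Y$.
Thus the action of $T$ extends to $Y$, and $\varphi$ is equivariant.
\end{proof}

\section{Twisted toric varieties}

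We keep Setting~\ref{setting}.
Let $\sigma_1,\dots,\sigma_s$ be the maximal cones of $\Sigma$, and put
\[
G=\{\pm1\}^s\rtimes\mathfrak S_s.
\]
Since $\Sigma$ is symmetric, inversion on $T$ extends to $X$.
So $G$ acts on $X^s$ by inversions and permutations of the factors.

In this section $k$ is a field of characteristic different from $2$ that has a Galois extension $K$ with group $G$.
Every number field qualifies, by Hilbert's irreducibility theorem, because $G$ is a reflection group over $\mbQ$.
Let
\[
W=(X^s\times_k\Spec K)/G.
\]
This is a smooth projective $k$-variety with $W_K\cong X^s_K$.
Let $\msp\in W$ be the closed point under $(\msp_{\sigma_1},\dots,\msp_{\sigma_s})$.

\begin{Thm}\label{thm:descent}
The variety $W$ is rational over $k$, and $W_K$ is covered by affine spaces.
However, no birational map $W\dashrightarrow\mbP^{ns}$ defined over $k$ is regular at $\msp$.
\end{Thm}

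\begin{proof}
In the coordinates $(t_i-1)/(t_i+1)$ on each factor, $G$ acts linearly.
Hence $W$ is birational to the twist of a linear representation, which is an affine space by Hilbert's Theorem 90.
The variety $W_K$ is a smooth complete split toric variety, so it is covered by affine spaces.

Suppose that a birational map $W\dashrightarrow\mbP^{ns}$ over $k$ is regular at $\msp$.
Over $K$ it is given by Laurent polynomials $f_0,\dots,f_{ns}\in K[M^s]$ without a common factor.
Let $\mcM$ be the corresponding linear system on $X^s$ over an algebraic closure, and let $Q\subset M^s_{\mbR}$ be its Newton polytope.

The ratios $f_i/f_0$ are invariant under the semilinear action of $G$.
So each element of $G$ multiplies all the $f_i$ by the same unit of $K[M^s]$, and hence carries $Q$ to a translate of itself.
Let $u$ be the barycenter of the vertices of $Q$.
Then $Q-u$ is $G$-invariant, and so is its support function $h$.

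The restrictions of $h$ to the $s$ factors $N_{\mbR}\subset N^s_{\mbR}$ are therefore one and the same even function $h_1$.
It is the support function of the projection $Q_1\subset M_{\mbR}$ of $Q-u$ to any factor.
The polytope $Q_1$ is not a point, since $Q-u\subset Q_1^s$.
By Lemma~\ref{lem:linear}, $h$ is linear on $-(\sigma_1\times\dots\times\sigma_s)$.
Restricting to the $i$-th factor shows that $h_1$ is linear on $-\sigma_i$.
As $i$ varies, these are all the maximal cones of $\Sigma$.
Theorem~\ref{thm:round} thus applies to $Q_1$, and since $h_1$ is even it gives $r>0$ with
\[
r|\xi|\le h_1(\xi)\le\kappa r|\xi|\qquad(\xi\in N_{\mbR}).
\]

Let $\xi=(\xi_1,\dots,\xi_s)\in N^s$ have $\xi_i\ne0$, and let $\xi'$ be obtained from $\xi$ by changing the signs of all the other components.
By invariance and convexity,
\[
h(\xi)=\tfrac12\bigl(h(\xi)+h(\xi')\bigr)\ge h_1(\xi_i)\ge r\lambda(N).
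\]
On the other hand, $Q-u\subset(\kappa rB)^s$.
A nonzero vector of $M^s$ has a component of length at least $\lambda(M)$, so $c(Q)\le2\kappa r/\lambda(M)$.

It follows that Proposition~\ref{prop:NF} applies to $\mcM$ with $t=1/(r\lambda(N))$.
Then $K_{\mbP^{ns}}+\frac12H$, where $H$ is a hyperplane, is equivalent to an effective divisor.
Its degree is negative, which is a contradiction.
\end{proof}

\end{document}
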